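\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sE}{\mathsf E}
\newcommand{\sP}{\mathsf P}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{{\rm loc}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\bp}{\noindent{\sc Proof: }}
\newcommand{\ep}{\hfill$\Box$\par\medskip}

\begin{document}
\title{Hardy Spaces and Functional Calculus\\ on Algebraic Sets in the Polydisk}
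\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the restriction of $H^q(\D^n)$ to an arbitrary algebraic set, for
all $n$ and all $0<q<\infty$. A function extends if and only if the
nontangential maximal function of its local extension norms is in $L^q(\T^n)$.
The set may be singular or non-reduced, and may meet the torus in any way. The
extension is linear, and its norm depends on the set only through the degree.
As a result we obtain, for the compressed shifts on every such set, the
commutant, the spectral mapping theorem, and the norm of the functional
calculus up to constants. The extension theorem is false for $q=\infty$: there
is a toral hypersurface in $\D^4$ on which commutant lifting fails with every
constant.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Let $\D$ be the open unit disk, $\T$ its boundary, and $H^q(\D^n)$ the Hardy
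space of the polydisk. If $A\subseteq\C^n$ is an algebraic set, then by Cartan's
theorem each holomorphic function on $A\cap\D^n$ extends to $\D^n$. Which
functions have an extension in $H^q(\D^n)$?

The answer depends on how $A$ meets the torus. For the line $z_2=0$, the
restriction of $H^2(\D^2)$ is the Hardy space of the disk. For the line
$z_1=z_2$ it is the Bergman space. In the language of J.~Agler, J.E.~McCarthy
and M.~Stankus \cite{ams}, the first line is atoral and the second is toral.
Their paper shows that toral sets carry the uniqueness sets of Pick problems on
the bidisk and the models of commuting contractions of finite defect, and it
proposes function theory on these sets as a way to understand functional
calculus.

The extension question goes back to W.~Rudin \cite{rud}, and has been answered
for special sets. H.~Alexander \cite{ale} (for $q=\infty$) and S.~Zarantonello
\cite{zar} treated certain hypersurfaces that stay away from $\T^n$. G.~Henkin
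and P.~Polyakov \cite{hp} and K.~Adachi, M.~Andersson and H.R.~Cho \cite{aac}
treated sets that are smooth and in general position at the boundary, and
G.~Knese \cite{kne} treated distinguished varieties with no singularities on
$\T^2$. Exact descriptions are known for the diagonal \cite{ho}, its
infinitesimal neighborhoods \cite{fr}, and curves defined by finite Blaschke
products \cite{cla}.

We answer the question for every polynomial ideal. For $w\in\D^n$, let
$\|f\|_w$ be the least norm of a bounded extension of $f$ to a box of fixed
hyperbolic size around $w$, and let $f^*$ be the nontangential maximal function
of $w\mapsto\|f\|_w$. Theorem~\ref{main} says that, for $0<q<\infty$,
$$
\inf\{\|F\|_{H^q(\D^n)} : F \mbox{ extends } f\}\ \asymp\ \|f^*\|_{L^q(\T^n)} .
$$
Criteria of this local kind have antecedents in the work of J.~Bruna,
A.~Nicolau and K.~{\O}yma on sequences in the disk \cite{bno}, and of
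W.~Alexandre and E.~Mazzilli on singular hypersurfaces in strictly convex and
strictly pseudoconvex domains \cite{am1,am2}.

The main application is to model theory. Let $T=(T_1,\dots,T_n)$ be the
compression of the shifts on $H^2(\D^n)$ to the orthogonal complement of the
functions that vanish on $A$. In Theorem~\ref{model} we prove that
$$
\|f(T)\|\ \asymp\ \sup_w\|f\|_w ,
$$
that the commutant of $T$ consists of the $f(T)$ for which this is finite, and
that the spectrum of $f(T)$ is the closure of $f(A\cap\D^n)$. In one variable,
D.~Sarason's theorem \cite{sar} says that each operator in the commutant comes
from a bounded function with the same norm. The norm cannot be preserved on the
polydisk (see \cite{ds}). Theorem~\ref{counter} shows that there need not be a
bounded function at all, even when $A$ is a toral variety in $\C^4$ of degree
one in each variable. The example uses four variables in an essential way, and
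we do not decide the case $q=\infty$ in fewer.

The difficulty in the extension theorem is that $A$ can look like a cylinder in
one variable over a long range of scales. Errors made at these scales must not
accumulate. We handle this by attaching to each point a second, larger box,
whose sides are long in the cylindrical directions. Division by the ideal,
carried out relative to these boxes, gives a smooth extension whose
$\db$-derivatives are summable over scales. The other tools are classical:
Beilinson's resolution of the diagonal, Douady's privileged neighborhoods,
slowly varying weights in the style of H\"ormander, weighted Cauchy kernels,
and the Fefferman--Stein inequality, used as in \cite{fj}.

Section~\ref{s1} states the extension theorem. Section~\ref{s2} contains the
algebra, Section~\ref{s3} constructs the smooth extension, and
Section~\ref{s4} corrects it to a holomorphic one. Section~\ref{s5} treats
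model theory, and Section~\ref{s6} gives the counterexample.

\section{Local norms on algebraic sets}\label{s1}

Let $I$ be an ideal in $\C[z_1,\dots,z_n]$, generated by polynomials of degree
at most $d$, with zero set $Z_I$. For holomorphic functions on an open set,
write $f\equiv g$ if every germ of $f-g$ lies in the ideal generated by $I$.
On a polydisk this means, by Cartan's Theorem B, that $f-g$ is a combination of
the generators with holomorphic coefficients. The classes of $Hol(\D^n)$ modulo
$\equiv$ are the sections of $\cO/I\cO$. If $I$ is the ideal of an algebraic set
$A$, they are the holomorphic functions on $A\cap\D^n$.

Fix $0<\theta\le 1/4$. For $w\in\D^n$ put
$$
y_j=\theta(1-|w_j|^2),\qquad B_w=\{z: |z_j-w_j|<y_j,\ 1\le j\le n\}.
$$

\begin{definition}
{\rm For $f\in Hol(\D^n)$, $w\in\D^n$ and $x\in\T^n$, let
\begin{align*}
\|f\|_w&=\inf\Big\{\sup_{B_w}|g| : g\in Hol(B_w),\ g\equiv f \mbox{ on } B_w\Big\},\\
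f^*(x)&=\sup\{\|f\|_w : |x_j-w_j|<16(1-|w_j|),\ 1\le j\le n\}.
\end{align*}}
\end{definition}

Both depend only on the class of $f$, and $\|f\|_w=0$ if $B_w$ misses $Z_I$.
The function $f^*$ is lower semicontinuous.

\begin{theorem}\label{main}
Let $0<q<\infty$ and $f\in Hol(\D^n)$. There is $F\in H^q(\D^n)$ with
$F\equiv f$ if and only if $f^*\in L^q(\T^n)$. In that case
$$
C^{-1}\|f^*\|_q\ \le\ \inf\{\|F\|_{H^q}:F\equiv f\}\ \le\ C\|f^*\|_q ,
$$
where $C$ depends only on $n,d,q$ and $\theta$. For each $q_0>0$ there is one
linear operator $\mathcal E$ on classes such that $\mathcal Ef\equiv f$ and
$\|\mathcal Ef\|_{H^q}\le C(n,d,q,q_0,\theta)\|f^*\|_q$ for all
$q\in[q_0,\infty)$.
\end{theorem}

For example, let $I=(z_1-z_2)$. Then $f^*(x)$ is essentially the maximum of
$|f(z,z)|$ over the part of a Stolz angle at $x_1$ where $1-|z|\ge|x_1-x_2|$.
Integrating over $\T^2$ gives the Bergman norm.

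The left inequality in the theorem is easy. If $F\equiv f$, then $f^*$ is
dominated by a nontangential maximal function of $F$. Since $|F|^{q/2}$ is
dominated by the Poisson integral of its boundary values, the Hardy--Littlewood
theorem in each variable gives $\|f^*\|_q\le C\|F\|_{H^q}$. So we must
construct $\mathcal E$. We may assume that $I\ne0$.

Products, quotients and integer powers of vectors are taken coordinatewise. For
$S\subseteq\{1,\dots,n\}$, we write $e_S$ for its indicator vector,
$y^S=\prod_{j\in S}y_j$, and $\partial^S=\prod_{j\in S}\partial_j$. Constants
depend on $I$ only through $d$.

\section{Resolutions and division}\label{s2}

We shall rescale $I$ by affine maps, and we need a resolution that survives
every limit of rescalings.

Regard the generators of $I$ as sections of $\cO(d,\dots,d)$ on
$X=(\mathbb P^1)^n$. They cut out a subscheme $Y_0$. By generic flatness, only
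finitely many Hilbert polynomials arise in this way for given $n$ and $d$. Let
$\cH$ be the union of the corresponding Hilbert schemes \cite{gro}. It is
compact in the classical topology, and is invariant under the maps
$t\mapsto a+bt$, where all $b_j\ne0$. For $Y\in\cH$, let $\mathcal I_Y$ be its
ideal sheaf and $I_Y$ the ideal of its affine part. Thus $I_{Y_0}=I$.

Apply Serre's theorems and base change to the universal family
\cite[III.8.8, III.12.11]{har}. We get an integer $D\ge1$ such that, for all
$Y\in\cH$ and $J\subseteq\{1,\dots,n\}$, the sheaf
$\mathcal I_Y((D,\dots,D)-e_J)$ is globally generated and has no higher
cohomology. Its space of sections $E_J(Y)$ is a subspace of the space $P_J$ of
polynomials in $t$ of multidegree at most $(D,\dots,D)-e_J$, and it varies
continuously with $Y$. The space $E_\emptyset(Y)$ generates $I_Y$.

Let $\xi_J$ be the standard basis of the exterior algebra of $\C^n$, and let
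$\iota_j$ be the contractions. Put
$$
\sE_0(Y)=\C,\qquad \sE_k(Y)=\bigoplus_{|J|=k-1}E_J(Y)\,\xi_J\quad(1\le k\le n+1).
$$
Define $\sP_k$ in the same way from the spaces $P_J$, with the monomials
orthonormal. Let $\Pi_Y$ be the orthogonal projection of $\sP=\bigoplus\sP_k$
onto $\sE(Y)=\bigoplus\sE_k(Y)$. For $z\in\C^n$ define
$\delta(z):\sP_k\to\sP_{k-1}$ by
$$
\delta(z)=\sum_j(z_j-t_j)\iota_j\quad(k\ge2),\qquad \delta(z)\phi=\phi(z)\quad(k=1).
$$
Then $\delta(z)^2=0$, and $\delta(z)$ preserves $\sE(Y)$.

\begin{lemma}\label{res}
For $Y\in\cH$, the complex $(\C[z]\otimes\sE(Y),\delta)$ is a free resolution
of $\C[z]/I_Y$.
\end{lemma}
\bp
On $\C^n\times X$, the sections $z_j-t_j$ of $\cO(e_j)$ cut out the graph
$t=z$, which lies in the affine chart. There they are polynomial variables over
$\C[t]$, so they form a regular sequence on the pullback of $\mathcal I_Y$.
Their Koszul complex, tensored with $\mathcal I_Y(D,\dots,D)$, therefore
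resolves the module $I_Y$ placed on the graph. Its terms have no higher
cohomology, so it stays exact when we take global sections.
\ep

For $\sigma\in[0,1]^n$, call the pair $(Y,\sigma)$ {\em good} if the complex of
germs at $\zeta=0$ of holomorphic $\sE(Y)$-valued functions, with differential
$\delta(\sigma\zeta)$, is exact in positive degrees. If no $\sigma_j$ is zero,
the pair is good by Lemma~\ref{res}.

To allow zeros, we measure how far $Y$ is from a cylinder. Let $v(0)$ be the
wedge product of a basis of $E_\emptyset(Y)$, and let $v(a)$ be its image under
the translation $t\mapsto t+a$. Put
$$
\nu_j(Y)=|v(e_j)-v(0)|\,/\,|v(0)| .
$$
This is a continuous function on $\cH$.

\begin{lemma}\label{good}
There is $\eta_0>0$ such that $(Y,\sigma)$ is good whenever
$\nu_j(Y)\le\eta_0$ for all $j$ with $\sigma_j=0$.
\end{lemma}
\bp
Goodness depends only on $Y$ and the set $Z=\{j:\sigma_j=0\}$. Fix $Z$, and
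suppose first that $\nu_j(Y)=0$ for $j\in Z$. For these $j$, the space
$E_\emptyset(Y)$ is invariant under translation by $e_j$, and so under its
logarithm $\partial_j$. Hence $I_Y$ is generated by polynomials that do not
involve the variables $z_j$, $j\in Z$. These variables then form a regular
sequence on $\C[z]/I_Y$, unless that module is zero. In either case the
resolution stays exact in positive degrees when they are set equal to zero.
Passing to germs in all the variables $\zeta$ is a flat extension, so the pair
is good.

Goodness is an open condition on $Y$. Indeed, by the Buchsbaum--Eisenbud
criterion \cite[\S1.4]{bh}, it says that for each $k\ge1$ the minors of size
$\sum_{i\ge k}(-1)^{i-k}\dim\sE_i(Y)$ of the $k$th differential have a common
zero set of codimension at least $k$ at the origin, or do not all vanish there.
In local frames these minors are polynomials of bounded degree that vary
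continuously with $Y$, and local dimension is upper semicontinuous. So the set
of $Y$ that are not good is compact, and $\max_{j\in Z}\nu_j$ has a positive
lower bound on it.
\ep

Thus the compact set
$$
\mathcal G=\{(Y,\sigma): \mbox{for each } j,\ \nu_j(Y)\le\eta_0 \mbox{ or }\sigma_j\ge2^{-n-2}\}
$$
consists of good pairs. Let $\cB_r=H^\infty(r\D^n)$.

\begin{lemma}\label{div}
For every $r>0$ there are $r'\in(0,r)$ and bounded operators
$$
s(\Pi,\sigma):\cB_r\otimes\sP_k\to\cB_{r'}\otimes\sP_{k+1},
$$
depending smoothly on $(\Pi,\sigma)\in{\rm End}(\sP)\times\mathbb R^n$, with the
following properties. Let $(Y,\sigma)\in\mathcal G$, $s=s(\Pi_Y,\sigma)$ and
$\delta=\delta(\sigma\zeta)$. Then $sh$ takes values in $\sE_{k+1}(Y)$, and
$\delta sh=h$ on $r'\D^n$ in each of these cases:

{\rm(i)} $k\ge1$, $h\in\cB_r\otimes\sE_k(Y)$ and $\delta h=0$;

{\rm(ii)} $k=0$ and $h\in\delta(\cB_r\otimes\sE_1(Y))$.
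\end{lemma}
\bp
By compactness and a partition of unity, it is enough to define $s$ near
$(\Pi_{Y_1},\sigma_1)$, for one pair $(Y_1,\sigma_1)\in\mathcal G$. We need only
consider $\Pi$ that preserve the grading.

Douady's theorem \cite[\S7]{dou} says that a finite free resolution near $0$
has arbitrarily small privileged neighborhoods. These are compact polycylinders
$\Delta$ such that the complex of sections, continuous on $\Delta$ and
holomorphic inside, is exact in positive degrees and has complemented images.
Choose such a $\Delta\subset r\D^n$ for $(Y_1,\sigma_1)$, and let $\delta_1$ be
the differential. There is then a bounded operator $s_1$ of degree $+1$ with
$\delta_1s_1+s_1\delta_1=1$ in positive degrees.

For nearby $(\Pi,\sigma)$ put
$$
\Lambda=(\Pi_{Y_1}\Pi|_{\sE(Y_1)})^{-1}\Pi_{Y_1},\qquad
\delta'=\Lambda\,\delta(\sigma\zeta)\,\Pi,\qquad \Phi=\delta's_1+s_1\delta'.
$$
Then $\Phi$ is invertible in positive degrees. Define
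$s=\Pi\,\Phi^{-1}s_1\Lambda$, and restrict the result to a polydisk
$r'\D^n\subset\Delta$.

If $\Pi=\Pi_Y$, then $\Pi:\sE(Y_1)\to\sE(Y)$ is an isomorphism with inverse
$\Lambda$. So $\delta'^2=0$, and $\delta'$ commutes with $\Phi$ between positive
degrees. If $h$ has positive degree and $\delta'h=0$, then
$\delta'\Phi^{-1}s_1h=\Phi^{-1}\delta's_1h=h$. If $h=\delta'g$ has degree zero,
then $\Phi^{-1}s_1h=g-\delta'\Phi^{-1}s_1g$, and again
$\delta'\Phi^{-1}s_1h=h$.
\ep

\section{Smooth extensions}\label{s3}

Choose a basis $\phi_1,\dots,\phi_m$ of $E_\emptyset(Y_0)$. Regard
$\phi_i(w+\tau)$ as a polynomial in $\tau$, and expand
$$
\phi_1(w+\tau)\wedge\dots\wedge\phi_m(w+\tau)=\sum_\omega\pi_\omega(w)\,\omega
$$
in the basis of wedge products $\omega$ of monomials. Let $\cF$ be the set of
all nonzero polynomials $\partial^\alpha\pi_\omega$, $\alpha\ge0$. Their number
and degrees are bounded in terms of $n$ and $d$. Define functions of
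$w\in\D^n$ by
$$
[p]^2=\sum_\gamma|\partial^\gamma p(w)|^2y^{2\gamma},\qquad
\ell_j^2=1+\sum_{p\in\cF}\frac{[\partial_jp]^2}{[p]^2},\qquad \eps_j=y_j\ell_j .
$$
Since $y_j[\partial_jp]\le[p]$, we have $\eps_j\le C$. Since $\cF$ contains the
nonzero derivatives of its members,
\begin{equation}\label{der}
[\partial^\alpha p]\le\ell^\alpha[p]\qquad(p\in\cF).
\end{equation}
One should think of $\eps_j(w)$ as the extent to which $I$ depends on $z_j$ in
$B_w$. For a constant $\eta\in(0,1]$, put
$$
\rho_j=y_j+\eta/\ell_j,\qquad \lambda_j=y_j/\rho_j=\eps_j/(\eps_j+\eta).
$$
Let $Y_w\in\cH$ be the preimage of $Y_0$ under $\tau\mapsto w+\rho\tau$.

\begin{lemma}\label{eta}
If $\eta$ is small enough, then $(Y_w,\lambda^i)\in\mathcal G$ for all
$w\in\D^n$ and $1\le i\le n+2$.
\end{lemma}
\bp
For $Y_w$, the vector $v(a)$ has coordinates
$\rho^{|\omega|}\pi_\omega(w+\rho a)$, where $|\omega|$ is the total multidegree
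of $\omega$. Translations by $a\in\overline{\D}^n$ are uniformly bounded
operators, so $|v(a)|\le C|v(0)|$. As $y_j\le\rho_j$, Cauchy's estimates give
$\rho^{|\omega|}[\pi_\omega]\le C|v(0)|$. By Taylor's formula and (\ref{der}),
$$
|\pi_\omega(w+\rho_je_j)-\pi_\omega(w)|\le(e^{\rho_j\ell_j}-1)[\pi_\omega].
$$
Since $\rho_j\ell_j=\eps_j+\eta$, we get $\nu_j(Y_w)\le C(\eps_j+\eta)$, with
$C$ independent of $\eta$. Choose $\eta$ with $2C\eta\le\eta_0$. Then
$\nu_j(Y_w)\le\eta_0$ if $\eps_j\le\eta$, and $\lambda_j\ge1/2$ otherwise.
\ep

Fix this $\eta$, so that $\lambda_j\asymp\eps_j$.

\begin{definition}
{\rm Let $L\subseteq\{1,\dots,n\}$, and let $b\ge0$ be any function on $\D^n$.
A smooth function $a$ on $\D^n$, with values in a Banach space, belongs to
$\Sigma_L(b)$ if, for all $\alpha$ and $\beta$,
$$
y^{\alpha+\beta}\|\partial^\alpha\db^\beta a\|\le C_{\alpha\beta}\;b\;\eps^{L\cup\supp\beta}.
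$$
We write $\Sigma=\Sigma_\emptyset(1)$, and call $a>0$ {\em slow} if
$a\in\Sigma_\emptyset(a)$.}
\end{definition}

Below, the constants $C_{\alpha\beta}$ depend only on $\alpha,\beta,n,d,\theta$.
The product and chain rules give the following facts.

\medskip
(a) $\Sigma_L(b)\,\Sigma_{L'}(b')\subseteq\Sigma_{L\cup L'}(bb')$ and
$\db_j\Sigma_L(b)\subseteq\Sigma_{L\cup\{j\}}(b/y_j)$.

(b) A fixed smooth function of finitely many real members of $\Sigma$ is in
$\Sigma$.

(c) Sums, products and real powers of slow functions are slow. If $a$ is slow,
then $\db_j\log a\in\Sigma_{\{j\}}(1/y_j)$.

(d) If $j\in L$, multiplication by $y_j$ maps $\Sigma_L(b)$ to
$\Sigma_L(by_j)$, and multiplication by $\db_j\log y_j$ maps it to
$\Sigma_L(b/y_j)$. This holds because $y_j$ depends only on $w_j$.

\begin{lemma}\label{slow}
Each $\rho_j$ is slow, $\lambda_j\in\Sigma_{\{j\}}(1)$, and
$\Pi_{Y_w}\in\Sigma$. Consequently $s(\Pi_{Y_w},\lambda^i)\in\Sigma$.
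\end{lemma}
\bp
Let $p\in\cF$ and $S=\supp\beta$. The function
$y^{\alpha+\beta}\partial^\alpha\db^\beta[p]^2$ is a combination of terms
$$
y^{\alpha+\beta}\;\partial^{\gamma+\alpha'}p\;\overline{\partial^{\gamma+\beta'}p}\;
\partial^{\alpha-\alpha'}\db^{\beta-\beta'}y^{2\gamma}.
$$
Such a term is at most $C[p]\,|\partial^{\gamma+\beta'}p|\,y^{\gamma+\beta'}$,
and it vanishes unless $S\subseteq\supp(\gamma+\beta')$. So it is at most
$C[p]\,y^S[\partial^Sp]\le C\eps^S[p]^2$, by (\ref{der}). Thus $[p]$ is slow,
and so is $\ell_j$. Moreover $y_j\in\Sigma_{\{j\}}(\rho_j)$, because $y_j$
depends only on $w_j$ and $y_j\le C\rho_j\eps_j$. The first two assertions
follow.

Fix $w^0$. The space $\sE(Y_w)$ is obtained from $\sE(Y_{w^0})$ by the
substitution $\tau\mapsto a+b\tau$, where $a=(w-w^0)/\rho(w^0)$ and
$b=\rho(w)/\rho(w^0)$. Hence $\Pi_{Y_w}$ is a smooth function of $(a,b)$. Its
derivatives at $a=0$, $b=(1,\dots,1)$ are bounded independently of $w^0$, since
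Grassmannians are compact. At $w=w^0$, the derivatives of $a$, $\bar a$ and $b$
obey the estimates defining $\Sigma$; note that $y_j\db_j\bar a_j=\lambda_j$
there. So $\Pi_{Y_w}\in\Sigma$. As this matrix is Hermitian, the real and
imaginary parts of its entries are in $\Sigma$, and (b) applies.
\ep

Let $\kappa(t,w)=(1-|w|^2)/|1-\bar wt|$ for $t,w\in\D$. Note that
$\kappa\le2$. We let $\delta$ act on the coefficients of differential forms, so
that it commutes with $\db$.

\begin{prop}\label{smooth}
Let $f\in Hol(\D^n)$. For $0\le k\le n$ there is a smooth $\sE_k(Y_0)$-valued
$(0,k)$-form $u_k$ on $\D^n$, depending linearly on the class of $f$, such
that:

{\rm(i)} $f-u_0$ is a combination of elements of $I$ with smooth coefficients;

{\rm(ii)} $\db u_k=\delta u_{k+1}$ for $k<n$;

{\rm(iii)} uniformly in $t\in\D^n$, the coefficient $u_{k,L,J}(w,t)$ of
$\xi_J\,d\bar w_L$ belongs to
$$
\Sigma_L\Big(\ \frac{\|f\|_w}{y^L}\ \prod_{j=1}^n\kappa(t_j,w_j)^{-D}\
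\prod_{j\in J}|1-\bar w_jt_j|^{-1}\Big).
$$
(For $k=0$, take $L=J=\emptyset$.)
\end{prop}
\bp
Consider $\sE(Y_0)$-valued functions $U=\sum_JU_J(w,z,t)\xi_J$, defined for $z$
near $w$, smooth in $w$ and holomorphic in $z$. For them, $\db$ will mean
differentiation in $\bar w$ with $z$ and $t$ fixed. Define the rescalings
$$
(\Theta_iU)(w)(\zeta)=\sum_J\rho^J\,U_J(w,\ w+y\lambda^i\zeta,\ w+\rho\tau)\,\xi_J .
$$
They take values in $\sE(Y_w)$, they determine $U$, and
$\Theta_i\,\delta(z)=\delta(\lambda^{i+1}\zeta)\,\Theta_i$. In the scale
$\Theta_i$ we use the operator $s=s(\Pi_{Y_w},\lambda^{i+1})$ of
Lemma~\ref{div}, as Lemma~\ref{eta} permits for $i\le n+1$.

We shall construct forms $U_k=\sum_{|L|=k}U_{k,L}\,d\bar w_L$ and constants
$r_k>0$ such that $\db U_{k-1}=\delta U_k$ and
\begin{equation}\label{ind}
\Theta_{k+1}U_{k,L}\in\Sigma_L(\|f\|_w/y^L),\quad\mbox{with values in }
\cB_{r_k}\otimes\sP_k .
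\end{equation}

{\em The first step.} Regard $\Theta_1f$ as a function with values in
$\cB_{1/2}$. Define $V$ by $\Theta_1V=s\,\Theta_1f$, and put $U_0=f-\delta V$.
Fix $w^0$, and let $g\equiv f$ on $B_{w^0}$. By Lemma~\ref{div}(ii), the
operator $1-\delta s$ annihilates $\Theta_1(f-g)$ for $w$ near $w^0$. So near
$w^0$,
$$
\Theta_1U_0=(1-\delta s)\,\Theta_1g,\qquad (\Theta_1g)(w)(\zeta)=g(w+y\lambda\zeta).
$$
Since $g$ is holomorphic, each derivative $\db_j$ of $\Theta_1g$ must fall on
some $y_i\lambda_i$, and $y_i\lambda_i\in\Sigma_{\{i\}}(y_i)$ by (d). By
Cauchy's estimates, $\Theta_1g$ satisfies at $w^0$ the estimates of
$\Sigma_\emptyset(\sup|g|)$. Now use Lemma~\ref{slow} and take the infimum over
$g$. This proves (\ref{ind}) for $k=0$. It also shows that $U_0$ depends only on
the class of $f$.

{\em The inductive step.} Let $k<n$, $h=\Theta_{k+1}U_{k,L}$ and $j\notin L$.
Since $y\lambda^{k+1}=y^{k+2}\rho^{-k-1}$, the chain rule gives
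\begin{align*}
(\Theta_{k+1}\db_jU_{k,L})_J={}&\db_jh_J
+\sum_i(\db_j\log\rho_i)\big((k+1)\zeta_i\partial_{\zeta_i}-\tau_i\partial_{\tau_i}-1_{i\in J}\big)h_J\\
&-(k+2)(\db_j\log y_j)\,\zeta_j\partial_{\zeta_j}h_J .
\end{align*}
The terms on the first line are in $\Sigma_{L'}(\|f\|_w/y^{L'})$, where
$L'=L\cup\{j\}$, on the polydisk of radius $r_k/2$. We pass from $\Theta_{k+1}$
to $\Theta_{k+2}$ by the substitution $\zeta\mapsto\lambda\zeta$. As an operator
from $\cB_{r_k/2}$ to $\cB_{r_k/4}$ this is smooth in $\lambda$ near $[0,1]^n$,
so it belongs to $\Sigma$. It turns the last term into
$$
-(k+2)\,\lambda_j(\db_j\log y_j)\,\zeta_j\,(\partial_{\zeta_j}h_J)(\lambda\zeta),
$$
and $\lambda_j\db_j\log y_j\in\Sigma_{\{j\}}(1/y_j)$ by (d). Therefore
$\Theta_{k+2}\db_jU_{k,L}\in\Sigma_{L'}(\|f\|_w/y^{L'})$.

Define $U_{k+1}$ by $\Theta_{k+2}U_{k+1}=s\,\Theta_{k+2}\db U_k$, using
Lemma~\ref{div} with $r=r_k/4$. Then (\ref{ind}) holds for $k+1$. If $k\ge1$,
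then $\delta\db U_k=\db^2U_{k-1}=0$. If $k=0$, then $\db U_0=-\delta\db V$. In
both cases Lemma~\ref{div} gives $\delta U_{k+1}=\db U_k$.

Finally, let $u_k$ be the restriction of $U_k$ to $z=w$. Then (i) is clear, and
(ii) holds because $U_k$ is holomorphic in $z$. By (\ref{ind}),
$$
u_{k,L,J}(w,t)=\rho^{-J}\sum_{\gamma\le(D,\dots,D)-e_J}c_\gamma(w)\Big(\frac{t-w}{\rho}\Big)^\gamma,
\qquad c_\gamma\in\Sigma_L(\|f\|_w/y^L).
$$
As $1/\rho_j\in\Sigma_\emptyset(1/y_j)$ and
$t_j-w_j\in\Sigma_\emptyset(|1-\bar w_jt_j|)$, we get (iii).
\ep

\section{Holomorphic extensions}\label{s4}

Suppose that $f^*\in L^q$, where $q\ge q_0$. Put $\mu=D+1+1/q_0$. Fix an integer
$N\ge\mu+2$, and let $M=N-D$. Then $M>1$ and $qM>1$.

Call a smooth function $g$ on $\D^n$ {\em tempered of order $\mu$} if
$y^{\alpha+\beta}\partial^\alpha\db^\beta g=O(\prod_jy_j^{-\mu})$ for all
$\alpha,\beta$. Since $f^*\ge\|f\|_w$ on a set of measure comparable to
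$\prod_jy_j$, we have $\|f\|_w\le C\|f^*\|_q\prod_jy_j^{-1/q}$. So the
coefficients of the forms $u_k$ are tempered of order $\mu$.

Let $K_j$ be the operator that acts in the $j$th variable by
$$
Kg(z)=\frac1\pi\int_\D g(w)\Big(\frac{1-|w|^2}{1-\bar wz}\Big)^N\frac{dA(w)}{z-w}.
$$
Then $\db_jK_j=1$. For $0<\mu'\le N-1$, both $K_j$ and $K_j\db_j$ preserve the
functions tempered of order $\mu'$. This follows from
$$
\int_\D\frac{dA(w)}{|1-\bar wz|^{\mu'+1}|z-w|}\le C(1-|z|)^{-\mu'}
$$
and the interior estimates for $\db$. On such functions, operators in different
variables commute. Define
$$
\cK(g\,d\bar z_L)=\prod_{i<j}(1-K_i\db_i)\,K_jg\;d\bar z_{L\setminus\{j\}},\qquad j=\min L .
$$
This is the tensor product of the one variable homotopies, so
$\db\cK+\cK\db=1$ in positive degrees.

Put $v_{n+1}=0$, and $v_k=\cK(u_k-\delta v_{k+1})$ for $k=n,\dots,1$. By
descending induction and Proposition~\ref{smooth}(ii), each form
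$u_k-\delta v_{k+1}$ is $\db$-closed. In particular
\begin{equation}\label{formula}
F=\mathcal Ef:=u_0-\delta v_1=\sum_{k=0}^n(-\delta\cK)^ku_k
\end{equation}
is holomorphic. The difference $F-f$ is a combination of elements of $I$ with
smooth coefficients. Taking the holomorphic parts of the Taylor series at any
point shows that $F-f$ lies in the formal ideal generated by $I$. By Krull's
theorem, $F\equiv f$. It remains to estimate $F$.

\begin{lemma}\label{point}
For $a\in\D^n$,
$$
|F(a)|\le C\sum_{S\subseteq\{1,\dots,n\}}\ \int_{\D^S}\|f\|_w\;\eps^S(w)
\prod_{j\in S}\frac{\kappa(a_j,w_j)^M\,dA(w_j)}{y_j\,|a_j-w_j|},
$$
where $w_j=a_j$ for $j\notin S$.
\end{lemma}
\bp
At $z=a$, the leftmost $\delta$ in each term of (\ref{formula}) sets $t=a$. This
substitution can be made at the start. Let $m_j$ be multiplication by
$z_j-a_j$. Then $F(a)$ is a sum of boundedly many terms
$$
\pm\big(A_1\cdots A_n\,u_{k,L,J}(\cdot,a)\big)(a),
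$$
where $A_j$ is a word in the letters $m_j$, $K_j$ and $K_j\db_j$. The letter
$m_j$ occurs once if $j\in J$, and not otherwise. The letter $K_j$ occurs once
if $j\in L$, and not otherwise, and it stands to the right of every $K_j\db_j$.

Let $S\supseteq L$ be the set of $j$ for which $A_j$ involves an integration.
Since $\db_jm_j=m_j\db_j$ and $\db_jK_j=1$, the word $A_j$ reduces to
$m_j^bK_jm_j^c$ if $j\in L$, and to $m_j^bK_jm_j^c\db_j$ if
$j\in S\setminus L$. A word with $m_j$ on the left gives zero at $a$. So in
every nonzero term $J\subseteq S$, and the term is
$$
\pm\Big(\prod_{j\in S}K_j\Big)\big(m^J\,\db^{S\setminus L}u_{k,L,J}(\cdot,a)\big)(a).
$$
Now apply Proposition~\ref{smooth}(iii), using
$|w_j-a_j|\le|1-\bar w_ja_j|$ and $\kappa(a_j,a_j)=1$.
\ep

For a dyadic arc $Q\subseteq\T$ of normalized length $|Q|$, let
$$
W_Q=\{rx: x\in Q,\ |Q|/2<1-r\le|Q|\}.
$$
These sets partition $\D$. For a dyadic rectangle $R=\prod Q_j$, let
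$W_R=\prod W_{Q_j}$. The next lemma says that the weights $\eps^S$ are, on most
of each rectangle, dominated by functions that are summable over scales.

\begin{lemma}\label{sparse}
There are functions $h_j(b,x)\ge0$, defined for $b>0$ and almost every
$x\in\T^n$, such that $\sum_{i\ge0}h_j(2^{-i},x)\le C$, and the following holds.
For every dyadic rectangle $R$ and every $w\in W_R$, there is a set
$G\subseteq R$ with $|G|\ge|R|/2$ on which $\eps_j(w)\le Ch_j(|Q_j|,x)$ for all
$j$.
\end{lemma}
\bp
Let $\psi(u)=\min(u,1/u)$, with $\psi(0)=0$, and put
$$
h_j(b,x)=b+\sum_{p\in\cF}\psi\big(b\,|\partial_jp(x)/p(x)|\big).
$$
The sum over $b=2^{-i}$ is bounded, because $\sum_i\psi(2^{-i}u)\le4$.

Given $\eta_1>0$, there is a constant $C$ such that every nonzero polynomial
$p$ of bounded degree satisfies
$$
C^{-1}[p](w)\le|p(x)|\le C[p](w)
$$
for $x\in R$ outside a set of measure $\eta_1|R|$. To see this, substitute
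$x=w+y\zeta$ and normalize so that $[p](w)=1$. The polynomials then range over
a compact set that does not contain $0$. The sides of $R$ range over a compact
family of nondegenerate circular arcs and segments. A nonzero polynomial
vanishes only on a null subset of a product of such arcs, so the claim follows
by compactness.

Apply this to all $p\in\cF$, with $\eta_1=1/(2\,\#\cF)$. On at least half of $R$
we then have
$|Q_j|\,|\partial_jp(x)/p(x)|\asymp y_j[\partial_jp]/[p]\le1$ for all $p$ and
$j$. Since $\eps_j\le y_j+\sum_py_j[\partial_jp]/[p]$, the lemma follows.
\ep

\noindent{\sc Proof of Theorem~\ref{main}:}
Fix $0<r<1$ and $S$. Let $F_S(x)$ be the term indexed by $S$ in
Lemma~\ref{point}, at the point $a=rx$. It suffices to prove that
$\|F_S\|_q\le C\|f^*\|_q$, with $C$ independent of $r$.

Let $R$ range over the dyadic rectangles with $|Q_j|/2<1-r\le|Q_j|$ for
$j\notin S$. Put
$$
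c_R=\sup_{W_R}\|f\|_w,\qquad b_R=\sup_{W_R}\eps^S,\qquad
h_R(x)=1_R(x)\prod_{j\in S}h_j(|Q_j|,x).
$$
We have $c_R\le f^*$ on $R$. So by Lemma~\ref{sparse},
\begin{equation}\label{sum}
\sum_Rc_Rh_R\le Cf^*,
\end{equation}
and $b_R\le Ch_R$ on a set $G_R\subseteq R$ with $|G_R|\ge|R|/2$.

Let $\cM$ be the strong maximal operator on $\T^n$. Since
$|1-\bar w_jrx_j|\ge|x_j-w_j|/2$,
$$
\int_{W_Q}\frac{\kappa(rx_j,w_j)^M\,dA(w_j)}{y_j\,|rx_j-w_j|}
\le C\Big(\frac{|Q|}{|Q|+{\rm dist}(x_j,Q)}\Big)^M .
$$
Averaging $1_{G_R}$ over a smallest rectangle that contains $R$ and $x$ gives
$$
\prod_{j=1}^n\frac{|Q_j|}{|Q_j|+{\rm dist}(x_j,Q_j)}\le C\,\cM1_{G_R}(x).
$$
For $j\notin S$, only the arc $Q_j$ that contains $x_j$ contributes to
$F_S(x)$. Therefore
$$
F_S\le C\sum_Rc_Rb_R(\cM1_{G_R})^M\le C\sum_R(\cM g_R)^M,\qquad g_R=(c_Rh_R)^{1/M}.
$$
The Fefferman--Stein inequality \cite{fs}, applied in each variable, says that
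$\cM$ is bounded on $L^{qM}(\ell^M)$. With (\ref{sum}), this gives
$$
\|F_S\|_q\le C\Big\|\sum_Rc_Rh_R\Big\|_q\le C\|f^*\|_q .
$$
The operator $\mathcal E$ is linear, and it does not depend on $q\ge q_0$.
\ep

\section{Application to model theory}\label{s5}

Let $\mathcal N^q_I=\{F\in H^q(\D^n):F\equiv0\}$. The relation $\equiv$ is
preserved by locally uniform limits, so this is a closed invariant subspace.
The operator $1-\mathcal E$ is a bounded projection onto it. Thus:

\begin{cor}
For every polynomial ideal $I$ and every $0<q<\infty$, the subspace
$\mathcal N_I^q$ is complemented in $H^q(\D^n)$.
\end{cor}

Let $\cQ_I=H^2(\D^n)\ominus\mathcal N_I^2$, and let $T_j$ be the compression to
$\cQ_I$ of multiplication by $z_j$. If $I$ is the ideal of an algebraic set
$A$, then $\cQ_I$ is the closed span of the Szeg\H{o} kernels at the points of
$A\cap\D^n$. We identify $\cQ_I$ with the space of classes of $H^2$ functions,
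and write $f(T)$ for multiplication by the class of $f$. For a polynomial $f$
this has its usual meaning. Put $\|f\|_\loc=\sup_w\|f\|_w$.

\begin{theorem}\label{model}
The bounded operators on $\cQ_I$ that commute with $T_1,\dots,T_n$ are exactly
the operators $f(T)$ with $f\in Hol(\D^n)$ and $\|f\|_\loc<\infty$. For such
$f$,
$$
C^{-1}\|f\|_\loc\le\|f(T)\|\le C\|f\|_\loc ,
$$
where $C$ depends only on $n,d$ and $\theta$. The spectrum of $f(T)$ is the
closure of $f(Z_I\cap\D^n)$.
\end{theorem}
\bp
We have $(fg)^*\le\|f\|_\loc\,g^*$, so the upper bound follows from
Theorem~\ref{main}.

Let $\Psi$ commute with $T$, and let $f$ represent the image under $\Psi$ of the
class of $1$. Then $\Psi g\equiv fg$ for polynomials $g$, and hence for all
$g\in H^2$. Take $g(z)=\prod_j(1-\bar w_jz_j)^{-1}$. There is $F\equiv fg$ with
$\|F\|_2\le\|\Psi\|\prod_j(1-|w_j|^2)^{-1/2}$. On $B_w$ we have $F/g\equiv f$ and
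$|F/g|\le C\|\Psi\|$. So $\|f\|_\loc\le C\|\Psi\|$.

If $z\in Z_I\cap\D^n$, the Szeg\H{o} kernel at $z$ is an eigenvector of $f(T)^*$
with eigenvalue $\overline{f(z)}$. Conversely, suppose that $|f|\ge c>0$ on
$Z_I\cap\D^n$. Then the class of $f$ has an inverse in $\cO/I\cO$. Let $B_w'$ be
the boxes defined by a smaller constant $\theta'$. Suppose that $B_w'$ meets
$Z_I$, and choose $g\equiv f$ on $B_w$ with $|g|\le2\|f\|_\loc$. If $\theta'$ is
small enough, independently of $w$, the Schwarz lemma gives $|g|\ge c/2$ on
$B'_w$. So the inverse class has local norms at most $2/c$ with respect to
$\theta'$. By the first part of the proof, $f(T)$ is invertible. Applying this
to $f$ minus a constant finishes the proof.
\ep

\begin{cor}
Let $A_1$ and $A_2$ be algebraic sets that meet $\D^n$. The closed spans of the
Szeg\H{o} kernels on $A_1\cap\D^n$ and on $A_2\cap\D^n$ make a positive angle if
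and only if these two sets are at positive Kobayashi distance.
\end{cor}
\bp
Normalized kernels at nearby points are nearly parallel, so the condition is
necessary. If it holds, choose $\theta$ so that no box meets both sets. Let $I$
be the ideal of $A_1\cup A_2$, and let $f$ be $0$ on $A_1$ and $1$ on $A_2$.
Then $\|f\|_\loc\le1$. So $f(T)^*$ is a bounded operator that vanishes on the
first span and is the identity on the second.
\ep

\section{Bounded functions on a toral variety}\label{s6}

Let $n=4$, $\theta=1/4$, and
$$
p=(z_1-z_2)(z_3-z_4)-(1-z_1)(1-z_2)(z_3+z_4).
$$
With $u=z_1-z_2$ and $e=(1-z_1)(1-z_2)$, we have $p=z_3(u-e)-z_4(u+e)$. Since
$u$ and $e$ are coprime, $p$ is irreducible. The function
$u/e=(1-z_1)^{-1}-(1-z_2)^{-1}$ is purely imaginary on $\T^2$, so
$|u-e|=|u+e|$ there. Thus $Z_p\cap\T^4$ has real dimension three, and $p$ is
toral by the dimension criterion in \cite[\S2]{ams}.

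Let $\Omega$ be the union of the boxes $B_w$ that meet $Z_p$. It contains all
points within a fixed Kobayashi distance of $Z_p\cap\D^4$.

\begin{theorem}\label{counter}
There is a bounded holomorphic function on $\Omega$ whose restriction to
$Z_p\cap\D^4$ has no extension in $H^\infty(\D^4)$. Consequently
Theorem~\ref{main} is false for $q=\infty$, and for $I=(p)$ some bounded
operator commuting with $T$ is not the compression of any bounded multiplier.
\end{theorem}
\bp
Such a function defines a class with $\|f\|_\loc<\infty$, so the consequences
follow from Theorem~\ref{model}. If every function in $H^\infty(\Omega)$ had a
bounded extension from $Z_p\cap\D^4$, the closed graph theorem would give a
uniform bound for the least norm of an extension. It is therefore enough to
find polynomials $f_L$ with $\sup_\Omega|f_L|\le C\log L$, all of whose
extensions have norm at least $c\sqrt L$.

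Let $g_m(z_1,z_2)=\frac1m\sum_{i=0}^{m-1}z_1^iz_2^{m-1-i}$. For a large integer
$L$, put $K=L^22^L$ and
$$
f_L=(1-z_1^K)\sum_{j=0}^Lg_{2^jK}(z_1,z_2)\,g_{2^{L-j}}(z_3,z_4).
$$

{\em The upper bound.} Let $s=|1-z_1|$ and
$a=\max(|z_1-z_2|,1-|z_1|,1-|z_2|)$. Define $b$ like $a$, with $z_3,z_4$ in
place of $z_1,z_2$. Then $|g_m(z_1,z_2)|\le\min(1,2/(ma))$, so
\begin{equation}\label{upper}
|f_L|\le\min(2,Ks)\sum_{j=0}^L\min\Big(1,\frac{2}{2^jKa}\Big)\min\Big(1,\frac2{2^{L-j}b}\Big).
\end{equation}
If $b<1/2$ and $a<s/2$ at a point of $Z_p\cap\D^4$, then $|z_3+z_4|>1/2$ and
$|1-z_2|>s/2$, so $ab\ge s^2/4$. Each of $a,b,s$ varies by a bounded factor on a
box. Hence at every point of $\Omega$ we have $b\ge c$, or $a\ge cs$, or
$ab\ge cs^2$. In the first two cases (\ref{upper}) is bounded by a geometric
series. In the third, the sum in (\ref{upper}) is at most
$$
C\Big(1+\log^+\frac1{K2^Lab}\Big)\le C\Big(1+\log^+\frac{L}{Ks}\Big).
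$$
In all cases $|f_L|\le C\log L$.

{\em The lower bound.} Suppose that $G\in H^\infty(\D^4)$ agrees with $f_L$ on
$Z_p$. We may assume that $\|G\|_\infty\le L$. Then $G-f_L=pH$ with $H$
holomorphic, and $|pH|\le4L$. Use a tilde for restriction to the points
$(z,z,w,w)$. We claim that
\begin{equation}\label{close}
|\tilde G-\tilde f_L|\le96L\,|1-z|^2/\beta,\qquad \beta=(1-|z|)(1-|w|).
\end{equation}
This is clear if $24|1-z|^2\ge\beta$. Otherwise, consider the torus
$$
z_1=z,\quad z_3=w,\quad|z_2-z|=(1-|z|)/2,\quad|z_4-w|=(1-|w|)/2 .
$$
On it, $|p|\ge\beta/4-3|1-z|^2\ge\beta/8$. So $|\tilde H|\le32L/\beta$ by the
maximum principle. Since $|\tilde p|\le2|1-z|^2$, the claim follows.

Let $k(z)=g_K(z,1)^3$. As $\|g_K(\cdot,1)\|_2=K^{-1/2}$ and
$|1-z|\,|g_K(z,1)|\le2/K$,
$$
\|k\|_2\le K^{-1/2},\qquad\|(1-z)^2k\|_2\le4K^{-5/2}.
$$
Also $\|(1-z^K)k\|_2\ge cK^{-1/2}$, because $|(1-z^K)k|$ is bounded below on an
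arc of length $1/K$ about $e^{i\pi/K}$.

For $0\le j\le L$, let $\Lambda_j$ be the orthogonal projection of $H^2(\D^2)$
onto the span of the monomials $z^mw^{2^{L-j}-1}$ with $m\le5\cdot2^jK$. These
projections are mutually orthogonal, and
$$
\Lambda_j(k\tilde f_L)=(1-z^K)\,k(z)\,z^{2^jK-1}w^{2^{L-j}-1}.
$$
On the torus $|z|=1-2^{-j-1}/K$, $|w|=1-2^{j-L-1}$, the monomials in the range
of $\Lambda_j$ have modulus at least an absolute constant, and
$1/\beta=4K2^L$. So Parseval's identity on this torus and (\ref{close}) give
$$
\|\Lambda_j(k\tilde G-k\tilde f_L)\|_2\le CL\cdot K2^L\cdot K^{-5/2}=CL^{-1}K^{-1/2}.
$$
For large $L$, therefore, $\|\Lambda_j(k\tilde G)\|_2\ge\frac c2K^{-1/2}$ for
every $j$. Summing the squares,
$$
\|G\|_\infty K^{-1/2}\ge\|k\tilde G\|_2\ge\tfrac c2\sqrt L\,K^{-1/2},
$$
which is the required bound.
\ep

\end{document}
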